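\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\Qb{\overline{\mathbb{Q}}}
\def\Zb{\overline{\mathbb{Z}}}
\def\Vv{\mathcal{V}}
\def\Nn{\mathcal{N}}
\def\Ll{\mathcal{L}}
\def\Tt{\mathcal{T}}
\def\Ss{\mathcal{S}}
\def\Oo{\mathcal{O}}
\def\rr{\mathfrak{r}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qtn}[thm]{Question}

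\title{Harmonic norms and the density of integral local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that integral representations are Zariski dense in the representation varieties of the fundamental group of any compact K\"ahler manifold, in every rank and for every linear algebraic group. The proof rests on a $p$-adic counterpart of the circle of flat connections of a harmonic bundle: every $p$-adic local system belongs to a one-parameter family which becomes bounded in the limit. This family is obtained from a system of walls that we attach to any pluriharmonic map to the Bruhat--Tits building of $GL_r$.
\end{abstract}

\section*{Introduction}

A linear representation is \emph{integral} if the coefficients of all its characteristic polynomials are algebraic integers. In this paper, we prove that the fundamental group of a compact K\"ahler manifold has a Zariski dense set of integral representations. The main step is to deform an arbitrary $p$-adic representation towards a bounded one.

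\subsection{Non-abelian Hodge theory}

Let $X$ be a connected compact K\"ahler manifold. Non-abelian Hodge theory regards the representations of $\pi_1(X)$ as a first cohomology set, and looks there for the structures that exist on $H^1(X,\C)$. The Hodge structure has a well understood counterpart. A semisimple flat bundle has a harmonic metric, hence a Higgs field $\theta$ and a circle of flat connections $\nabla+\lambda^{-1}\theta+\lambda\theta^\ast$. Daniel \cite{Dan} showed that this circle is a single variation of Hodge structures of infinite dimension, with monodromy in a loop group. By letting the Higgs field tend to zero, Simpson \cite{Sim} proved that on a projective manifold every representation deforms to a variation of Hodge structures.

Much less is known about the counterpart of the lattice $H^1(X,\Z)$. This role should be played by the integral representations $\pi_1(X)\to GL_r(\Qb)$. The semisimple ones are those which can be conjugated into $GL_r(\Zb)$ \cite{Bass}. The following question is asked, for algebraic varieties, by Litt (\cite{Litt}, question 5.4.3(2)).

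\begin{qtn}\label{qtn}
Are the integral representations Zariski dense among all representations of $\pi_1(X)$?
\end{qtn}

At the isolated points of the character variety, a positive answer amounts to Simpson's integrality conjecture (\cite{Sim}, p.~9). In general, one has to find integral points on every irreducible component, whatever its dimension. For an arbitrary finitely presented group, a component may have none \cite{dJE}. We refer to \cite{LL}, section 1.3, for the role of such density statements in the arithmetic of isomonodromy equations.

\subsection{Summary of our results}

We answer question \ref{qtn}. Let $G\subset GL_r$ be any algebraic subgroup defined over $\Qb$.

\begin{thmintro}\label{thmA}
Let $X$ be a connected compact K\"ahler manifold. The integral representations are Zariski dense in $\Hom(\pi_1(X),G)$.
\end{thmintro}

When $G$ is reductive, the integral points are thus dense in every irreducible component of the $G$-character variety. The same holds in the jump loci of the first cohomology group:

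\begin{thmintro}\label{thmB}
Let $W$ be an algebraic representation of $G$ and let $d\geq0$. The integral representations are Zariski dense in the closed subset of $\Hom(\pi_1(X),G)$ defined by $\dim H^1(X,W_\rho)\geq d$.
\end{thmintro}

Both theorems are deduced in section \ref{sec_int} from a statement about a single prime. Let $K$ be a finite extension of $\Q_p$. Let $\Lambda$ be the Banach algebra of series $\sum_{u\in\R}c_uT^u$, with $c_u\in K$, such that for each $\eps>0$ only finitely many $|c_u|$ exceed $\eps$.

\begin{thmintro}\label{thmC}
Let $\rho:\pi_1(X)\to GL_r(K)$ be a representation and let $G_\rho$ be the Zariski closure of its image. There exist an ultrametric norm on $K^r$ and a representation
$$\rho_T:\pi_1(X)\to G_\rho(\Lambda),\qquad \rho_T(\gamma)=\sum_{u\in\R}M_u(\gamma)T^u,$$
which is equal to $\rho$ at $T=1$ and satisfies $\|M_u(\gamma)\|\leq\exp(u)$ for all $u$ and $\gamma$.
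\end{thmintro}

The inequality has the following meaning. Give $T^u$ the absolute value $\exp(-su)$, with $0\leq s<1$. Then the series still converge, and $\rho_T(\gamma)$ has norm at most $\max_u\|M_u(\gamma)\|^{1-s}$. The representation thus becomes bounded when $s$ tends to $1$. This is a $p$-adic version of letting the Higgs field tend to zero. In rank one, $\rho_T(\gamma)=\rho(\gamma)T^{\log|\rho(\gamma)|}$.

Let us outline the construction. In section \ref{sec_norm}, we endow the local system with a harmonic norm. On a ramified cover of $X$, this norm determines holomorphic $1$-forms $\phi_i$. Near a general point, the local system splits into pieces whose norms grow like $\exp\Re\int\phi_i$. We would like to twist each piece as in rank one, but the splittings are not unique and do not glue.

In section \ref{sec_net}, we prove that to any finite precision there is \emph{exactly one} way of choosing them so that the pieces $i$ and $j$ get mixed only across level sets of $\Im\int(\phi_i-\phi_j)$, after a fixed rotation of the forms. Along such a wall, the twists of the two pieces agree. They therefore fit together, and in section \ref{sec_fam} they define $\rho_T$.

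\subsection{Further remarks}

\paragraph{Earlier results}
On smooth quasi-projective varieties, Esnault and Groechenig \cite{EG} proved that cohomologically rigid local systems, with finite determinant and quasi-unipotent monodromy at infinity, are integral. Klevdal and Patrikis \cite{KP} extended this to reductive groups. Under the same conditions on the determinant and at infinity, de Jong and Esnault \cite{dJE} proved that if there is an irreducible complex local system of rank $r$, then there is one over $\Zb_\ell$ for every $\ell$. The component in which it lies is not controlled. These proofs use the Langlands correspondence, which plays no role here.

Coccia and Litt \cite{CL} conjecture that, for quasi-projective varieties, the points over the integers of a \emph{single} number field are dense, and they prove this for $SL_2$ and $PGL_2$. The case of $SL_r$ on curves is the subject of the preprint \cite{OAI}. Theorem \ref{thmA} has no restriction on the rank, the group or the dimension. However, it gives no control on the number field, and we only treat compact manifolds.

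\paragraph{Origin of the method}
Harmonic maps to buildings are due to Gromov and Schoen \cite{GS}, and the forms $\phi_i$ are a standard tool \cite{Kat}, \cite{Eys}. Our walls are modelled on the spectral networks of Gaiotto, Moore and Neitzke \cite{GMN} (see also \cite{IM}), which produce local systems on a curve from rank one local systems on a spectral cover. Their relation with harmonic maps to buildings was put forward by Katzarkov, Noll, Pandit and Simpson \cite{KNPS}. In rank two on a curve, our deformation is a non-archimedean version of shearing along a lamination \cite{Bon}. That it should be unobstructed is suggested by the locality of the Floer theory of complex Lagrangians \cite{SV}. We also borrow Stokes structures from the theory of irregular connections \cite{Mal}, and a continuity argument from the microlocal theory of sheaves \cite{KaSc}. The new point is the existence and uniqueness of the walls in any dimension, with no assumption on the singularities or the multiplicities of the spectral cover.

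\tableofcontents

\section{Harmonic norms}\label{sec_norm}

In this section, we recall the non-archimedean analogue of harmonic metrics and describe it near a point.

\subsection{Definitions}

The field $K$ is a finite extension of $\Q_p$. Norms are ultrametric, and we write them additively: the \emph{weight} of a vector is $w(v)=\log\|v\|$, and the weight of a linear map is the logarithm of its operator norm. We write $\{w\leq c\}$ and $\{w<c\}$ for the corresponding sets of \emph{endomorphisms}. A norm on a finite-dimensional space has an orthogonal basis, so that the weights of non-zero elements form a closed discrete subset of $\R$.

Let $Y$ be a connected complex manifold of dimension $n$ and let $(\phi_i)_{i\in I}$ be a finite family of distinct closed holomorphic $1$-forms. We denote by $Y^\circ$ the set of points at which the $\phi_i$ take distinct values. Let $\Vv$ be a local system of finite-dimensional $K$-vector spaces, with a norm $w_x$ on each stalk. We assume that the norm is locally Lipschitz: locally on $Y$, there is a constant $L$ such that $|w_b(v)-w_{b'}(v)|\leq L\,d(b,b')$ for all non-zero flat sections $v$.

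We say that the notations are \emph{centered at $x$} when we work in a ball $U$ around $x$, identify the stalks over $U$ with $V=\Vv_x$, and write
$$z_i=\int_x\phi_i,\qquad h_i=\Re z_i,\qquad z_{ij}=z_i-z_j,\qquad h_{ij}=h_i-h_j.$$
A \emph{frame} in a ring is a family $e=(e_i)_{i\in I}$ of orthogonal idempotents with sum $1$.

\begin{defn}
A \emph{splitting} at $b$ is a frame $e$ in $\End V$ such that, for all $b'$ near $b$ and all $v$,
$$w_{b'}(v)=\max_i\big(w_b(e_iv)+h_i(b')-h_i(b)\big).$$
The norm is \emph{harmonic} if it has a splitting at every point outside a closed subset $S\subset Y$ of Hausdorff dimension at most $2n-2$.
\end{defn}

A splitting at $b$ is a splitting at all nearby points. If $e$ and $f$ are splittings at $b$, then for $b'$ near $b$ and $t\in\End V$,
\begin{equation}\label{eq_end}
w_{b'}(t)=\max_{i,j}\big(w_b(e_itf_j)+h_{ij}(b')-h_{ij}(b)\big).
\end{equation}

\begin{lem}\label{lem_split}
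Let $e$ be a splitting at $b$. A frame $f$ is a splitting at $b$ if and only if $w_b(f_i-e_i)<0$ for all $i$. In this case $f=ueu^{-1}$, where $u=\sum f_ie_i$ satisfies $w_b(u-1)<0$.
\end{lem}

\begin{proof}
For $i\neq j$, the function $h_{ij}$ has no local maximum. If $f$ is a splitting, equation \eqref{eq_end} with $t=1$ thus gives $w_b(e_if_j)<0$. Hence $e_i-f_i=e_i(1-f_i)-(1-e_i)f_i$ has negative weight. Conversely, if $w_b(f_i-e_i)<0$, then $u-1=\sum(f_i-e_i)e_i$ has negative weight near $b$. So $u$ is an isometry near $b$, and $ue_i=f_iu$.
\end{proof}

\subsection{Existence}

The building $\mathcal B$ of $PGL_r(K)$ is the space of norms on $K^r$ up to scaling. An apartment consists of the norms having a given orthogonal basis \cite{GI}. We use the following theorem. The existence is in \cite{GS}, section 7, and \cite{KS}, section 2; the regularity and the pluriharmonicity are theorems 6.4 and 7.3 in \cite{GS}.

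\begin{thm}[Gromov--Schoen]\label{thm_GS}
Let $X$ be a compact K\"ahler manifold and let $\pi_1(X)\to GL_r(K)$ be a representation fixing no point at infinity of $\mathcal B$. There is an equivariant Lipschitz map $\tilde X\to\mathcal B$ which, outside a closed set of Hausdorff codimension at least two, takes its values locally in an apartment and is pluriharmonic.
\end{thm}

\begin{prop}\label{prop_exist}
Let $\Vv$ be a $K$-local system on a connected compact K\"ahler manifold $X$. There exist a norm on $\Vv$, a connected compact complex manifold $Y$ with an action of a finite group $H$, and an $H$-invariant holomorphic map $q:Y\to X$ such that:
\begin{itemize}
\item outside an analytic subset of $X$ of codimension at least two, $q$ is a ramified Galois covering with group $H$;
\item the norm on $q^\ast\Vv$ is harmonic, for a family of forms which is permuted by $H$.
\end{itemize}
\end{prop}

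\begin{proof}
In rank one, the logarithm of the absolute value of the monodromy is a class in $H^1(X,\R)$. It is represented by the real part of a holomorphic $1$-form, and this gives a harmonic norm on $X$.

If $\Vv$ is irreducible, it preserves no proper flag and theorem \ref{thm_GS} applies. We fix the scaling by asking that the norm induced on $\det\Vv$ be the previous one. We get a Lipschitz norm which, locally outside a closed set of Hausdorff codimension two, has a flat orthogonal basis $(v_k)$ with pluriharmonic weights. Direct sums give such a norm on any semisimple local system.

In general, we describe $\Vv$ on a finite cover by relatively compact small balls, using block triangular transition matrices whose diagonal parts describe the semisimplification. After conjugation by a block scalar matrix, the transition matrices are as close as we wish to their diagonal parts. They are then still isometries for the norms already defined on the balls, and we obtain a norm on $\Vv$ with the same local properties.

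The unordered family of forms $2\partial w(v_k)$ does not depend on the basis, since the numbers $w_{b'}(v_k)-w_b(v_k)$ give the relative position of two norms. The elementary symmetric functions of these forms are bounded holomorphic symmetric differentials, and so they extend to $X$ \cite{Shi}. The polynomial that they define splits on a connected normal finite Galois covering of $X$. We take for $Y$ an equivariant resolution of this covering \cite{BM}, and for $\phi_i$ the distinct roots, pulled back to $Y$. These forms are closed, since they are locally exact on a dense open set. Finally $q$ is a local isomorphism outside a proper analytic subset, so that the condition on $S$ holds on $Y$.
\end{proof}

\subsection{Local structure}

From now on, the norm is harmonic. We center the notations at $x$ and fix $\delta\geq0$. Choose $\eps>0$ such that $w_x$ takes on $\End V$ no value other than $0$ within $3\eps$ of $0$, and no value other than $-\delta$ within $3\eps$ of $-\delta$. We always take $U$ so small that $|h_{ij}|<\eps$, and that $|w_b-w_x|<\eps$ on $\End V\setminus\{0\}$ for $b\in U$. Then, for $c=0$ and $c=-\delta$,
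\begin{equation}\label{eq_incl}
\{w_x<c\}\subset\{w_b<c-\eps\}\quad\text{and}\quad\{w_b\leq c\}\subset\{w_x\leq c\}.
\end{equation}
These inclusions will be used without further mention.

\begin{lem}\label{lem_cone}
Let $b\in U$. If $e$ is a splitting at points arbitrarily close to $b$, then $w_x(e_i)\leq0$ and $w_b(v)=\max_i(w_x(e_iv)+h_i(b))$. If $f$ is another such frame, then
\begin{equation}\label{eq_cone}
w_b(t)=\max_{i,j}\big(w_x(e_itf_j)+h_{ij}(b)\big)\qquad\text{for }t\in\End V.
\end{equation}
\end{lem}

\begin{proof}
For the first statement, we may assume by continuity that $e$ is a splitting at $b$. Then $w_b(e_i)\leq0$, hence $w_x(e_i)\leq0$. Consider the supremum of $|w_b(v)-w_x(v)-h_i(b)|$ over all $i$ and all non-zero $v\in e_iV$. It does not depend on $e$, since the element $u$ of lemma \ref{lem_split} is an isometry for both $w_b$ and $w_x$. It is a locally constant function of $b$, defined on an open subset of $U$ which contains $U\setminus S$ and is therefore connected and dense. It tends to $0$ when $b$ tends to $x$, so it vanishes. Equation \eqref{eq_cone} follows from the first statement.
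\end{proof}

We call \emph{classes} at $x$ the fibers $\alpha\subset I$ of the map $i\mapsto\phi_i(x)$.

\begin{prop}\label{prop_dec}
There are idempotents $F_\alpha\in\End V$, indexed by the classes at $x$, such that every $b\in Y^\circ$ near $x$ has a splitting $e$ with $\sum_{i\in\alpha}e_i=F_\alpha$ for all $\alpha$. In particular, every point of $Y^\circ$ has a splitting.
\end{prop}

\begin{proof}
Say that a family $F=(F_\alpha)$ is \emph{adapted} at $b$ if it comes in this way from a splitting at $b$. Choose a small box $[-1,1]\times B$ around $x=(0,0)$, with real coordinates $(s,\xi)$, together with an order on the classes and $c>0$, such that $\inf\partial_sh_i\geq\sup\partial_sh_j+c$ whenever the class of $i$ is greater than that of $j$. For almost every $\xi$, the segment $[-1,1]\times\{\xi\}$ avoids $S$.

We first show that some family is adapted along the whole of such a segment. By compactness, it is enough to glue a family $F$, adapted on $[-1,s_0]$, with a family $F'$, adapted on $[s_0,s_1]$. Write $F'=uFu^{-1}$ with $w_{s_0}(u-1)<0$. Gauss elimination gives $u=u_>u_<u_0$, where the three factors are congruent to $1$ modulo $\{w_{s_0}<0\}$, $u_0$ commutes with $F$, and $u_>-1$ (resp. $u_<-1$) lies in the blocks $F_\alpha(\End V)F_\beta$ with $\alpha>\beta$ (resp. $\alpha<\beta$). By \eqref{eq_end}, as long as a family is adapted, the weights in its blocks increase with $s$ if $\alpha>\beta$ and decrease if $\alpha<\beta$. Hence $u_>-1$ has negative weight on $[-1,s_0]$, and $F''=u_>Fu_>^{-1}$ is adapted there. Moreover $F'=u'F''u'^{-1}$ with $u'=u_>u_<u_>^{-1}$. The element $u'-1$ lies in the blocks $\alpha<\beta$ of $F''$, whose sum is also that of the blocks $\alpha<\beta$ of $F'$. So it has negative weight on $[s_0,s_1]$, and $F''$ is adapted there too.

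Shrink $B$ so that the weights of vectors at $(s,\xi)$ and $(s,\xi')$ differ by at most $c/4$. Let $F$ and $F'$ be adapted along two segments, let $\alpha>\beta$ and let $v\in F'_\beta V$. From $s=0$ to $s=1$, the weight of $F_\alpha v$ on the first segment grows by at least $c$ more than the weight of $v$ on the second. Since $F_\alpha$ does not increase weights on the first segment, we get $w_x(F_\alpha v)\leq w_x(v)-c/4$. The same holds for $\alpha<\beta$, using $s=-1$. Thus $F$ and $F'$ are conjugate under $1+\{w_x<0\}$, and a single family $F$ is adapted at almost every point near $x$.

If $x\in Y^\circ$, lemma \ref{lem_cone} now shows that $F$ is a splitting at $x$. For general $x$, let $b\in Y^\circ$ be close to $x$, let $f$ be a splitting at $b$ and put $t=F_\alpha-\sum_{i\in\alpha}f_i$. Then $w_{b'}(t)<0$ for almost every $b'$ near $b$, and \eqref{eq_end} gives $w_b(t)<0$. A conjugate of $f$ under $1+\{w_b<0\}$ is therefore the required splitting.
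\end{proof}

\section{Networks}\label{sec_net}

In this section, we show that on a compact manifold the local splittings of a harmonic norm can be chosen in a canonical way.

\subsection{Definition and main statement}

We fix a real number $\kappa$. With notations centered at $x$, we put $y_i=\Im z_i+\kappa h_i$ and $y_{ij}=y_i-y_j$. The \emph{walls} are the sets $\{y_{ij}=0\}$ for $i\neq j$, and a point is \emph{generic} if it lies on no wall. These notions depend on the center $x$.

\begin{defn}
A \emph{network} on an open subset of $U$, with values in a finite ring, assigns a frame $e(a)$ to each generic point $a$, in such a way that for every point $b$ and every $c\in\R$, the sum
$$E^e_c(b)=\sum_{y_i(b)=c}e_i(a)$$
is the same for all generic $a$ near $b$. Equivalently, $e_i(a)e_j(a')=0$ for generic $a,a'$ near $b$ whenever $y_{ij}(b)\neq0$. The \emph{values at $b$} are the frames that occur arbitrarily close to $b$.
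\end{defn}

We consider the finite rings $A_x^\delta=\{w_x\leq0\}/\{w_x<-\delta\}$. A network with values in $A^\delta_x$ is \emph{admissible} if each $e(a)$ is the image of a splitting at $a$. We lift its values to splittings without changing notations. Equation \eqref{eq_cone} applies to the values at $b$ of admissible networks.

\begin{defn}
A \emph{$\delta$-network at $x$} is a germ at $x$ of an admissible network with values in $A_x^\delta$, the notations being centered at $x$.
\end{defn}

Near a point $b$, the walls centered at $x$ are among the walls centered at $b$. By \eqref{eq_incl}, a $\delta$-network at $x$ thus induces a $\delta$-network at each nearby point. In this way, the $\delta$-networks form the stalks of a sheaf of sets $\Nn_\delta$ on $Y$. There are reduction maps $\Nn_\delta\to\Nn_{\delta'}$ for $\delta'\leq\delta$.

\begin{thm}\label{thm_net}
If $Y$ is compact, then $\Nn_\delta$ has exactly one global section, for every $\delta\geq0$.
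\end{thm}

The proof, given in subsection \ref{ss_cont}, is a continuity argument in $\delta$. Everything before it is local.

\subsection{Variations of a network}

\begin{lem}\label{lem_var}
Let $e$ be a network with values in $R$ and let $N\subset R$ be an ideal of square zero. The networks congruent to $e$ modulo $N$ are written uniquely as $(1+m)e(1-m)$, where $m=\sum_{i\neq j}m_{ij}$, with $m_{ij}(a)\in e_i(a)Ne_j(a)$, is subject to the following condition: for every $b$ and all $c\neq c'$, the element $E_c^e(b)m(a)E^e_{c'}(b)$ is the same for all generic $a$ near $b$.

If the left and right actions of the $e_i(a)$ on $N$ do not depend on $a$, this condition means that each $m_{ij}$ extends to a locally constant function on $\{y_{ij}\neq0\}$.
\end{lem}

\begin{proof}
A frame $f$ congruent to $e$ is of this form, with $m_{ij}=e_if_j$. Its partial sums are $E_c^e+[m,E^e_c]$, and the commutators $[m,E_c^e]$ record exactly the blocks $E^e_cmE^e_{c'}$ with $c\neq c'$.
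\end{proof}

Such a function $m$ is called a \emph{variation} of $e$.

\begin{lem}\label{lem_lift}
Let $b\in U\cap Y^\circ$, and let $N\subset\rr$ be nilpotent ideals in a finite ring $R$. Every germ at $b$ of a network with values in $R/N$, which is constant modulo $\rr$, lifts to $R$.
\end{lem}

\begin{proof}
Let $f$ and $g$ be frames in $R$, congruent modulo $\rr$. For $c$ different from the $y_i(a)$, put $f_<=\sum_{y_i(a)<c}f_i$ and $g_>=\sum_{y_i(a)>c}g_i$. Since $g_>$ is congruent to $1-f_<$, we have $R=f_<R\oplus g_>R$. Let $p(a,c)$ be the idempotent with $pR=f_<R$ and $(1-p)R=g_>R$. It is locally constant in $(a,c)$ and increases with $c$. Its increments at $c=y_i(a)$ thus form a network, which we denote by $[f,g]$.

We claim that every germ $e$ which is constant modulo $\rr$ is of this form. This is clear modulo $\rr$. Assume that $e=[f,g]$ modulo $\rr^l$. Modulo $\rr^{l+1}$, the two networks differ by a variation $m$. Near $b$, the sets $\{\pm y_{ij}>0\}$ are connected or empty, so that $m_{ij}$ takes on them constant values $m_{ij}^\pm$. We conjugate $f$ by a lift of $1+\sum m^+_{ij}$ and $g$ by a lift of $1+\sum m^-_{ij}$. Only the blocks with $y_{ij}>0$ move $f_<R$, and only those with $y_{ij}<0$ move $g_>R$. So this changes $[f,g]$ by the variation $m$, and the claim follows by induction.

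We apply the claim in $R/N$, and we lift the frames $f$ and $g$ to $R$.
\end{proof}

\subsection{Uniqueness}

\subsubsection{Good polydiscs}

Let $D\subset U$ be the zero set of $\prod_{i\neq j}z_{ij}$. By Hironaka's theorem, there is a proper modification $\sigma:U'\to U$, with $U'$ smooth, which is an isomorphism outside $D$ and such that $\sigma^{-1}(D)$ has normal crossings. Every point of $\sigma^{-1}(x)$ is then the center of arbitrarily small closed coordinate polydiscs $\Delta=\{|\zeta_k|\leq1\}$ on which, for $i\neq j$, the function $z_{ij}$ is the product of a non-constant monomial and a unit $u_{ij}$ with
$$\sum_k|\zeta_k\partial_k\log u_{ij}|\leq\frac12.$$
We call them \emph{good polydiscs}. We write $\Delta^\ast=\Delta\setminus\sigma^{-1}(D)$, and $Q$ for the interior of $\Delta^\ast$. Both are identified with subsets of $U\cap Y^\circ$.

The circle acts on $Q$ by scalar multiplication. Along its orbits, the argument of $z_{ij}$ increases with a speed that lies between two positive constants. The same is therefore true for
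$$\theta_{ij}=\arg(h_{ij}+\sqrt{-1}\,y_{ij}).$$

\subsubsection{A maximum principle}

Let $J=\{w_x\leq-\delta\}/\{w_x<-\delta\}$. This is an ideal of $A_x^\delta$, a bimodule over $A_x^0$ and a vector space over the residue field of $K$. If $t\in J$ is non-zero, with lift $\tilde t$, we put $\omega_b(t)=w_b(\tilde t)+\delta$; we also put $\omega_b(0)=-\infty$. By \eqref{eq_cone}, if $e$ and $f$ are values at $b$ of admissible networks, then
\begin{equation}\label{eq_omega}
\omega_b(t)=\max\{h_{ij}(b)\mid e_itf_j\neq0\}.
\end{equation}

\begin{lem}\label{lem_max}
Let $e$ and $f$ be admissible networks on $Q$, and let $m$ be a locally constant $J$-valued function on the generic points of an orbit $O$. Assume that
\begin{itemize}
\item for $b\in O$ and $c\neq c'$, the element $E^e_c(b)\,m\,E^f_{c'}(b)$ is the same on both sides of $b$;
\item $e_imf_j=0$ wherever $h_{ij}>0$.
\end{itemize}
Then $e_imf_j=0$ for all $i\neq j$.
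\end{lem}

\begin{proof}
The generic points of $O$ form finitely many arcs, on which $e$, $f$ and $m$ are constant. Assume that $e_imf_j\neq0$ on an arc where $y_{ij}>0$; the case $y_{ij}<0$ is symmetric. At the initial point $b$ of this arc, $\theta_{ij}(b)$ lies in $[\pi/2,\pi)$. We choose the arc and $(i,j)$ so that this number is minimal.

Let $c=y_i(b)$ and $c'=y_j(b)$, so that $c>c'$, and let $t=E^e_c(b)mE_{c'}^f(b)$. Using \eqref{eq_omega} with the frames just after $b$, we get $\omega_b(t)\geq h_{ij}(b)$. Using it with the frames just before $b$, we find $(k,l)$ such that $e_kmf_l\neq0$ before $b$, with $y_{kl}(b)=y_{ij}(b)$ and $h_{kl}(b)\geq h_{ij}(b)$. Then $\theta_{kl}(b)\leq\theta_{ij}(b)$, and $\theta_{kl}$ is strictly smaller at the initial point of the previous arc. This is a contradiction.
\end{proof}

\begin{prop}\label{prop_uniq}
Let $e$ and $f$ be two admissible networks on $Q$ with values in $A_x^\delta$, or two $\delta$-networks at $x$. Assume that
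\begin{equation}\label{eq_close}
w_a(e_i(a)-f_i(a))\leq-\delta
\end{equation}
for all $i$ and a dense set of generic points $a$. Then $e=f$.
\end{prop}

\begin{proof}
For $i\neq j$, the element $e_if_j=(e_i-f_i)f_j$ lies in $J$, and it vanishes where $h_{ij}>0$. We apply lemma \ref{lem_max} to $m=\sum_{i\neq j}e_if_j$ on each orbit, and get $e=f$ on $Q$. For germs, we use that the sets $Q$ cover the complement of $D$ in a neighbourhood of $x$.
\end{proof}

\begin{cor}\label{cor_glue}
Assume given, for each point of $\sigma^{-1}(x)$, a good polydisc centered there and an admissible network on the corresponding set $Q$, with values in $A^\delta_x$. If any two of them satisfy \eqref{eq_close} where both are defined, then they glue to a $\delta$-network at $x$.
\end{cor}

\begin{proof}
Two of these networks agree near any point of $\sigma^{-1}(x)$ interior to both polydiscs, by proposition \ref{prop_uniq} in a smaller polydisc. Since $\sigma$ is proper, they glue to a network $e$ on the complement of $D$ in a neighbourhood of $x$. Let $b\in D$ and $c\in\R$. In a small ball around $b$, the sum $\sum_{y_i(b)=c}e_i$ extends to a locally constant function on the complement of $D$. This complement is connected, so that $e$ satisfies the definition of a network at $b$ too.
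\end{proof}

\subsection{Existence at precision zero}

\begin{prop}\label{prop_zero}
There is exactly one $0$-network at $x$. Its values satisfy $\sum_{i\in\alpha}e_i=F_\alpha$ in $A^0_x$ for every class $\alpha$.
\end{prop}

\begin{proof}
Condition \eqref{eq_close} always holds for $\delta=0$. This gives uniqueness, and it is enough to construct the network on $Q$. We use the Stokes structures of appendix \ref{app}, in the ring $A=\bigoplus_\alpha F_\alpha A_x^0F_\alpha$. On $Q\times\R$, consider the functions
$$\eta_i(b,\psi)=h_i(b)\cos\psi+y_i(b)\sin\psi.$$
The sign of $\eta_i-\eta_j$ is that of $\cos(\theta_{ij}-\psi)$. By \eqref{eq_cone}, if $e$ is a splitting at $b$, the image of $\{w_b<0\}$ in $A_x^0$ is $\sum_{h_{ij}(b)<0}e_iA_x^0e_j$. By lemma \ref{lem_split}, the images of the splittings as in proposition \ref{prop_dec} thus form a Stokes structure on $Q\times\{0\}$. We shall extend it to $Q\times[-\pi/2,\pi/2]$.

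Let $O_b$ be the closed arc of the orbit with midpoint $b$ and with a fixed small angle, so that each $\theta_{ij}$ varies by less than $\pi$ on $O_b$. There is $\beta>0$ such that $\theta_{ij}(O_b)$ contains $[\theta_{ij}(b)-\beta,\theta_{ij}(b)+\beta]$ for all $b$ and all $i\neq j$. Assume that the structure is defined on $Q\times\{\psi_0\}$. By lemma \ref{lem_seg}, some frame belongs to it along $O_b\times\{\psi_0\}$. The ambiguity in this frame involves only the pairs $(i,j)$ with $\cos(\theta_{ij}-\psi_0)<0$ on the whole of $O_b$. These pairs satisfy $\eta_i<\eta_j$ at $(b,\psi)$ for $|\psi-\psi_0|\leq\beta$. The frame thus defines an equivalence class at $(b,\psi)$ which does not depend on its choice. As the same frame can be used for all points near $b$, this extends the Stokes structure to $|\psi-\psi_0|\leq\beta$. Finitely many steps give the required extension.

If $a$ is generic, each $\eta_i-\eta_j$ with $i\neq j$ changes sign exactly once on $\{a\}\times[-\pi/2,\pi/2]$. By lemma \ref{lem_seg}, exactly one frame $e(a)$ belongs to the structure along this segment. Taking $\psi=0$ shows that it comes from a splitting at $a$.

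It remains to check that $e$ is a network. Let $b\in Q$, and let $f$ and $g$ belong to the structure at $(b,\pi/2)$ and $(b,-\pi/2)$. Let $c$ be different from the $y_i(b)$. For generic $a$ near $b$, the idempotent $p=\sum_{y_i(b)<c}e_i(a)$ satisfies
$$pA=\sum_{y_i(b)<c}f_iA,\qquad(1-p)A=\sum_{y_i(b)>c}g_iA.$$
These two right ideals determine $p$, which is therefore independent of $a$.
\end{proof}

\begin{cor}\label{cor_reg}
If $b\in Y^\circ$, the values at $b$ of an admissible network are splittings at $b$. In particular, they are congruent modulo $\{w_b<0\}$.
\end{cor}

\begin{proof}
The induced $0$-network at $b$ is the constant one, given by any splitting at $b$.
\end{proof}

\subsection{Passing to the limit}

The next proposition is the main step.

\begin{prop}\label{prop_lim}
For $\delta>0$, the map of sheaves $\Nn_\delta\to\varprojlim_{\delta'<\delta}\Nn_{\delta'}$ is an isomorphism.
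\end{prop}

Injectivity follows from proposition \ref{prop_uniq}. For surjectivity, we consider compatible sections of the $\Nn_{\delta'}$, $\delta'<\delta$, on a fixed neighbourhood of $x$. At each point $b$, the rings $A_b^{\delta'}$ stabilize to
$$B_b=\{w_b\leq0\}/\{w_b\leq-\delta\}$$
when $\delta'$ tends to $\delta$. We thus get a germ $f^b$ of a network centered at $b$, with values in $B_b$. For a fixed $\delta'$ close to $\delta$, we have $\{w_{b'}<-\delta'\}=\{w_b\leq-\delta\}$ for all $b'$ near $b$. Hence:
\begin{equation}\tag{$\ast$}\label{eq_comp}
\text{for $b'$ near $b$, the germs at $b'$ of $f^{b'}$ and $f^b$ agree modulo }\{w_b\leq-\delta\}.
\end{equation}
We shrink $U$ so that this holds for $b=x$ and all $b'\in U$. In the rest of this subsection, the functions $z_{ij}$, $h_{ij}$ and $y_{ij}$ are centered at $x$.

We call \emph{solution} an admissible network with values in $A_x^\delta$, on an open subset of $U\setminus D$, whose germ at each point $b$ reduces to $f^b$ in $B_b$. It is enough to find a solution on $Q$ for every small enough good polydisc. Indeed, these solutions glue to a $\delta$-network at $x$ by corollary \ref{cor_glue}. This network induces the given sections outside $D$, hence everywhere by proposition \ref{prop_uniq}.

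\subsubsection{Walls do not accumulate}

A \emph{jump} is a triple $(b,i,j)$, with $b\in U\cap Y^\circ$ and $i\neq j$, such that $w_b(f_if'_j)>-\delta$ for two values $f,f'$ of $f^b$ at $b$. Its \emph{level} is $y_{ij}(b)$.

Since $f^x$ is a network, \eqref{eq_comp} shows that $w_x(f_if'_j)\leq-\delta$ whenever $y_{ij}(b)\neq0$. For a jump of non-zero level, this has to be an equality, and \eqref{eq_cone} gives
\begin{equation}\label{eq_jump}
w_b(f_if_j')=-\delta+h_{ij}(b),\qquad h_{ij}(b)>0.
\end{equation}

\begin{lem}\label{lem_jump}
\begin{enumerate}
\item Let $(b_l,i,j)$ be jumps of non-zero levels, with $b_l\to b\in U$ and $h_{ij}(b)>0$. Then $y_{ij}(b_l)=y_{ij}(b)$ for large $l$. If $b\in Y^\circ$, then $(b,i,j)$ is a jump.
\item Let $(b,i,j)$ be a jump of level $c\neq0$, such that $h_{ij}(b)$ is maximal among the jumps at $b$ of level $c$. Then $(b',i,j)$ is a jump for every $b'$ near $b$ with $y_{ij}(b')=c$.
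\end{enumerate}
\end{lem}

\begin{proof}
1. Let $f,f'$ give the jump at $b_l$. For large $l$, we have $w_b(f_if'_j)>-\delta$ by \eqref{eq_jump}. By \eqref{eq_comp}, the images of $f$ and $f'$ in $B_b$ are values of $f^b$ at $b_l$. Both assertions follow, since $f^b$ is a network centered at $b$.

2. Put $\lambda=-\delta+h_{ij}(b)$. For three values $f,f',f''$ of $f^b$ at $b$, write
$$f_if''_j=\sum_k(f_if'_k)(f'_kf''_j).$$
Let $k\neq i,j$. If $y_{ik}(b)$ and $y_{kj}(b)$ are both non-zero, the $k$-th term satisfies $w_x\leq-2\delta$, hence $w_b<-\delta$. Otherwise, one of them is equal to $c$. The corresponding factor satisfies $w_b\leq\lambda$ by maximality, and the other one satisfies $w_b<0$ by corollary \ref{cor_reg}. Using this corollary again for $k=i$ and $k=j$, we get
$$f_if''_j\equiv f_if'_j+f'_if''_j\quad\text{modulo }\{w_b<\lambda\}.$$
The class of $f^b_i(a)f^b_j(a')$ can thus be written $m(a')-m(a)$. The function $m$ is not constant near $b$, but it is constant on each side of the smooth hypersurface $\{y_{ij}=c\}$, because $f^b$ is a network. So it takes different values on the two sides. We conclude by \eqref{eq_comp}.
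\end{proof}

\begin{lem}\label{lem_level}
If the good polydisc $\Delta$ is small enough, all jumps in $\Delta^\ast$ have level $0$.
\end{lem}

\begin{proof}
Start with any good polydisc, and let $c\neq0$ be the level of a jump in $\Delta^\ast$. Fix $0<s<1/(2\sqrt{1+\kappa^2})$. On the jumps of level $c$ in $\Delta^\ast$, consider the positive function
$$\Psi(b,i,j)=h_{ij}(b)\prod_k|\zeta_k(b)|^s,$$
where the product is over the coordinates defining $\sigma^{-1}(D)$. By the first part of lemma \ref{lem_jump}, it attains its maximum at some $(b,i,j)$. The second part applies to this jump.

Assume that a variable $\zeta_k$ occurs in the monomial of $z_{ij}$, and that $|\zeta_k(b)|<1$. We move $\zeta_k$ alone, in such a way that $z_{ij}$ has velocity $1-\kappa\sqrt{-1}$. Then $y_{ij}$ remains equal to $c$, and $\log h_{ij}$ has derivative at least $1/|z_{ij}|$. Since $|\zeta_k\partial_k\log z_{ij}|\geq1/2$, the derivative of $\log|\zeta_k|$ is at most $2\sqrt{1+\kappa^2}/|z_{ij}|$ in absolute value. So $\Psi$ increases, which is absurd.

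All variables of this monomial thus have modulus $1$ at $b$, and $|z_{ij}(b)|\geq\min_\Delta|u_{ij}|$. If $|c|$ is small, this bounds $h_{ij}(b)$ from below by a positive constant independent of $c$. By the first part of lemma \ref{lem_jump} and the compactness of $\Delta$, the jumps satisfying this bound have finitely many levels. Hence the non-zero levels do not accumulate at $0$. As the $y_{ij}$ vanish at the center of $\Delta$, it remains to shrink $\Delta$.
\end{proof}

\subsubsection{Local solutions}

We fix a good polydisc as in lemma \ref{lem_level}. For $b\in Q$, the germ $f^b$ is then also a network for the walls centered at $x$. Indeed, a pair $(i,j)$ with $y_{ij}(b)\neq0$ gives no jump, and a pair with $y_{ij}(b)=0$ defines the same wall for both centers.

\begin{lem}\label{lem_loc}
There is a solution near every $b\in Q$.
\end{lem}

\begin{proof}
By corollary \ref{cor_reg} and lemma \ref{lem_lift}, the germ $f^b$ lifts to a network $e$ with values in the subring $\{w_b\leq0\}/\{w_x<-\delta\}$ of $A_x^\delta$. It is admissible by lemma \ref{lem_split}.

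The splittings at $b$ all define the same block decomposition $N=\bigoplus N_{ij}$ of the space $N=\{w_b\leq-\delta\}/\{w_b<-\delta\}$. By \eqref{eq_cone}, $N_{ij}=0$ unless $h_{ij}(b)=0$. Let $b'$ be close to $b$. By \eqref{eq_comp}, the networks $f^{b'}$ and $e$ differ in $B_{b'}$ by a variation $m$ with values in the ideal
$$\{w_b\leq-\delta\}/\{w_{b'}\leq-\delta\}=\bigoplus_{h_{ij}(b')>0}N_{ij}.$$
If $i\neq j$ and $h_{ij}(b)=0$, then $y_{ij}$ does not vanish near $b$, because $b\notin D$. By lemma \ref{lem_var}, $m_{ij}$ is therefore constant near $b'$. By \eqref{eq_comp} at $b'$, this constant is a locally constant function of $b'$ in the set $\{h_{ij}>0\}$, which is connected near $b$. So it is a fixed element $m_{ij}\in N_{ij}$. Conjugating $e$ by a lift of $1+\sum m_{ij}$, we get a solution.
\end{proof}

\subsubsection{Vanishing of the obstruction}

Let $\Ll$ be the sheaf of solutions on $Q$. All solutions reduce to $f^x$ modulo $J$, so that two of them differ by a variation with values in $J$. Since $J$ is a bimodule over $A^0_x$, such variations depend only on the $0$-network $e$ at $x$. Let $\Tt$ be the sheaf of those which satisfy $m_{ij}=0$ wherever $h_{ij}>0$. The difference of two solutions is a section of $\Tt$.

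Let us compute the stalk of $\Tt$ at $b$. We filter $J$ by $\omega_b$. By corollary \ref{cor_reg}, the values of $e$ at $b$ all act in the same way on the graded pieces. The piece of degree $c$ is $\bigoplus_{h_{ij}(b)=c}J_{ij}$, where $J_{ij}$ is isomorphic to $e_i(a)Je_j(a)$ for every generic $a$ near $b$. In particular, the dimension $d_{ij}$ of $J_{ij}$ does not depend on $b$.

We filter the germs of variations by $c=\max_a\omega_b(m(a))$. The leading term of a germ is then a collection of germs of locally constant functions $\{y_{ij}\neq0\}\to J_{ij}$, for $i\neq j$ and $h_{ij}(b)=c$. Every such collection occurs, because
$$a\mapsto\sum_{\pm y_{ij}(a)>0}e_i(a)\,t\,e_j(a)$$
is a variation for each $t\in J$ and each sign. If $h_{ij}(b)\geq0$, each local component of $\{y_{ij}\neq0\}$ meets $\{h_{ij}>0\}$. Hence a germ belongs to $\Tt_b$ if and only if $c<0$. This has three consequences:
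\begin{itemize}
\item conjugation by $1+m$, with $m$ in $\Tt$, preserves solutions, so that $\Ll$ is a torsor under $\Tt$ by lemma \ref{lem_loc};
\item an element of $\Tt_b$ is determined by its values on both sides of $b$ in the orbit of $b$, since the orbit crosses all walls transversally;
\item $\displaystyle\dim\Tt_b=\sum_{h_{ij}(b)<0}d_{ij}+\sum_{h_{ij}(b)<0,\ y_{ij}(b)=0}d_{ij}$.
\end{itemize}

\begin{proof}[End of the proof of proposition \ref{prop_lim}]
Let $O$ be an orbit. The sheaf $\Tt_{|O}$ is locally constant outside a finite set, and we can compute its Euler characteristic from the dimensions of its stalks. For $i\neq j$, the set $\{h_{ij}<0\}$ is a union of open arcs of $O$, each of which contains exactly one zero of $y_{ij}$. An arc contributes $-d_{ij}$ and a zero contributes $d_{ij}$. So the Euler characteristic vanishes.

By lemma \ref{lem_max}, $H^0(O,\Tt_{|O})=0$, and therefore $H^1(O,\Tt_{|O})=0$. Proper base change for the map $Q\to Q/S^1$ gives $H^1(Q,\Tt)=0$. The torsor $\Ll$ thus has a section on $Q$.
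\end{proof}

\subsection{The continuity argument}\label{ss_cont}

\begin{proof}[Proof of theorem \ref{thm_net}]
Let $N(\delta)$ be the set of global sections of $\Nn_\delta$. By propositions \ref{prop_zero} and \ref{prop_lim}, $N(0)$ is a point and $N(\delta)=\varprojlim_{\delta'<\delta}N(\delta')$ for $\delta>0$. At each point $x$, we have $A_x^{\delta'}=A_x^\delta$ if $\delta'$ is slightly greater than $\delta$. Hence $\Nn_\delta=\varinjlim_{\delta'>\delta}\Nn_{\delta'}$, and the compactness of $Y$ gives $N(\delta)=\varinjlim_{\delta'>\delta}N(\delta')$.

Given two elements of $N(\delta)$, the set of $\delta'\in[0,\delta]$ for which their reductions agree is thus non-empty, open and closed. So $N(\delta)$ has at most one element. It follows that the set of $\delta$ for which $N(\delta)$ is not empty is also open and closed in $[0,+\infty)$.
\end{proof}

\section{The family of local systems}\label{sec_fam}

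In this section, $Y$ is compact and we use the sections given by theorem \ref{thm_net} to twist the parallel transport. We fix a group homomorphism $\mu:\R\to\R$, which need not be continuous. The weight of a series in $T$ is the maximum of the weights of its coefficients.

\subsection{The twisted transport}

A \emph{chart} of precision $\delta$ is a ball $U$ around a point $x$, on which the section of $\Nn_\delta$ is given by a network centered at $x$. For each $b\in U$, we choose a value $e$ at $b$ and put
$$\tau(b)=\sum_ie_i\,T^{\mu(y_i(b))}.$$
This is an isometry for $w_b$, equal to the identity at $T=1$. Modulo $\{w_x<-\delta\}$, it is equal to $\sum_cE^e_c(b)T^{\mu(c)}$, which does not depend on the chosen value.

Let $\tau_b$ come from a chart centered at $b$. For $b'$ near $b$, we can use the same frame in the three terms below, and we get
$$\tau(b')\equiv\tau_b(b')\tau(b)\quad\text{modulo }\{w_b<-\delta\}.$$
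Hence, for two charts, the transition function $g=\tau'^{-1}\tau$ satisfies
\begin{equation}\label{eq_trans}
w_b(g(b')-g(b))<-\delta\quad\text{for $b'$ near $b$}.
\end{equation}

Let $\gamma$ be a piecewise smooth path. We subdivide it at points $b_0,\dots,b_N$ so that the $k$-th piece lies in a chart $\tau_k$. We identify the stalks along $\gamma$ by parallel transport and put
$$P^\delta(\gamma)=\tau_N(b_N)\tau_N(b_{N-1})^{-1}\cdots\tau_1(b_1)\tau_1(b_0)^{-1}\in\Hom(\Vv_{b_0},\Vv_{b_N})\otimes_K\Lambda.$$

\begin{prop}\label{prop_P}
The limit $P(\gamma)=\lim_{\delta\to\infty}P^\delta(\gamma)$ exists and depends only on the homotopy class of $\gamma$. It respects the composition of paths and is the usual parallel transport at $T=1$. It is compatible with direct sums, tensor products and morphisms of local systems with harmonic norms.
\end{prop}

\begin{proof}
Let $L$ be a Lipschitz constant for the norm and let $l$ bound the length of $\gamma$. The map $P^\delta(\gamma)$ is composed of isometries at the points $b_k$, and of the parallel transports between them, whose weights have sum at most $Ll$. If the isometries are modified by terms of weight less than $-\delta$, it changes by a term of weight at most $Ll-\delta$. We call such terms negligible. They form a group, which does not depend on the subdivision.

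By \eqref{eq_trans}, the class of $P^\delta(\gamma)$ modulo negligible terms is locally constant when the points $b_1,\dots,b_{N-1}$ move. It is unchanged when the subdivision is refined. It is also unchanged when one chart is replaced by another, since we can insert the new chart on a piece of length zero and then slide the end of this piece. So this class is independent of all choices, and is invariant under homotopies through paths of length at most $l$. A small chart of precision $\delta'>\delta$ is also one of precision $\delta$. Hence the $P^\delta(\gamma)$ form a Cauchy family, and the first assertions follow.

The direct sum and the tensor product of harmonic norms are harmonic, for the union and for the set of sums of the two families of forms. The direct sum and the tensor product of $\delta$-networks are $\delta$-networks, with functions $\tau_1\oplus\tau_2$ and $\tau_1\otimes\tau_2$. We conclude by the uniqueness in theorem \ref{thm_net}. Finally, let $\iota:\Vv_1\to\Vv_2$ be a morphism. For small $c\in K^\times$, the automorphism $1+c\iota$ of $\Vv_1\oplus\Vv_2$ is an isometry at every point. By uniqueness again, it commutes with $P$.
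\end{proof}

\subsection{A bound on the coefficients}

\subsubsection{Choice of the parameters}

Let $Y_0\subset Y$ be a finite set and let $o\in Y_0$. Let $\Gamma\subset\C$ be the group generated by the integrals of the $\phi_i$ along paths with both ends in $Y_0$, and by the integrals of the $\phi_i-\phi_j$ along paths from $o$ to a zero of $\phi_i-\phi_j$. It is countable, since a holomorphic function on the universal cover of $Y$ has countably many critical values.

We now choose $\kappa$ such that $z\mapsto\Im z+\kappa\Re z$ is injective on $\Gamma$; this excludes countably many numbers. We then choose $\mu$ such that the homomorphism
$$\nu:\C\to\R,\qquad\nu(z)=\Re z-\mu(\Im z+\kappa\Re z)$$
vanishes on $\Gamma$. The functions $\nu_i(x)=\nu(\int_o^x\phi_i)$ are well-defined on $Y$, though not continuous in general, and they vanish on $Y_0$. The difference $\nu_{ij}(x)=\nu_i(x)-\nu_j(x)$ depends only on the classes of $i$ and $j$ at $x$. With notations centered at $x$,
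\begin{equation}\label{eq_nu}
\nu_i(b)=\nu_i(x)+h_i(b)-\mu(y_i(b)).
\end{equation}

\subsubsection{Size of the walls}

\begin{prop}\label{prop_size}
Let $x\in Y$ and let $e,e'$ be values at $x$ of the section of $\Nn_\delta$. For all $i$ and $j$, we have $w_x(e_ie'_j)\leq\nu_{ij}(x)$ or $w_x(e_ie'_j)<-\delta$.
\end{prop}

\begin{proof}
The set of $\delta$ for which this holds at every point is an interval. It contains $0$ by proposition \ref{prop_zero}. We show that it is open and closed.

Assume that the statement holds for $\delta$. Near $x$, and for $\delta'$ slightly greater than $\delta$, the section of $\Nn_{\delta'}$ is induced by the $\delta$-network at $x$. Let $e,e'$ be values at $b$ of this network, with $w_b(e_ie'_j)\geq-\delta'$. Then $e_ie'_j\neq0$ in $A_x^\delta$, so that $y_{ij}(b)=0$. By \eqref{eq_cone} and \eqref{eq_nu},
\begin{equation}\label{eq_same}
w_b(e_ie_j')-\nu_{ij}(b)=w_x(e_ie'_j)-\nu_{ij}(x),
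\end{equation}
and this is non-positive. Openness follows by compactness.

Assume now that the statement holds for all $\delta'<\delta$. At every point, the values of the section of $\Nn_\delta$ then satisfy
\begin{equation}\label{eq_hyp}
w_x(e_ie'_j)\leq\max(\nu_{ij}(x),-\delta).
\end{equation}
Let $e$ be the $\delta$-network at $x$, and put $F_\alpha(a)=\sum_{i\in\alpha}e_i(a)$ for each class $\alpha$. By proposition \ref{prop_zero}, this is congruent to $F_\alpha$ modulo $\{w_x<0\}$. Let $\alpha,\beta$ be classes with $\nu_{\alpha\beta}(x)<-\delta$. Then $F_\alpha(a)F_\beta(a')$ lies in $J'=F_\alpha JF_\beta$, and we have to show that it vanishes.

If $\alpha'$ is a third class, the elements $F_\alpha(a)F_{\alpha'}(a')$ and $F_{\alpha'}(a')F_\beta(a'')$ have negative weights at $x$, which are also bounded by \eqref{eq_hyp}. Their product thus has weight less than $-\delta$. As in the proof of lemma \ref{lem_jump}, we deduce that
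$$F_\alpha(a)F_\beta(a')=m(a')-m(a)$$
for a function $m$ with values in $J'$. If $a$ and $a'$ are close to a point $b$, this difference is the sum of the $e_i(a)e_j(a')$ for $i\in\alpha$, $j\in\beta$ and $y_{ij}(b)=0$. A non-zero term has weight $-\delta+h_{ij}(b)$ at $b$, which is greater than $\nu_{ij}(b)$ by \eqref{eq_same}. By \eqref{eq_hyp} at $b$, this forces $h_{ij}(b)\leq0$.

The functions $z_{ij}$, for $i\in\alpha$ and $j\in\beta$, have the same non-zero differential at $x$. We choose real linear coordinates $(h,y,\dots)$ such that $dh_{ij}=dh$ and $dy_{ij}=dy$ at $x$. On a small cube $[-s,s]^{2n}$, these $y_{ij}$ are strictly increasing in $y$ and have the sign $\pm$ on the faces $y=\pm s$, and the $h_{ij}$ are positive on the face $h=s$. By what precedes, $m$ is constant near each point of these three faces. Their union is connected, so we can assume that $m=0$ near it.

Consider the segment in the direction $y$ through a generic point of the cube. It contains finitely many non-generic points. Put $J'_\pm(a)=\sum_{\pm y_{ij}(a)>0}e_i(a)J'e_j(a)$. If $a$ is just before a point $b$ of the segment and $a'$ is just after it, then
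$$J'_+(a')=\sum_{c\geq c'}E^e_c(b)J'E^e_{c'}(b).$$
This space contains both $J'_+(a)$ and $m(a')-m(a)$. Starting from the face $y=-s$, we get $m(a)\in J'_+(a)$ along the whole segment. Starting from the other face, we get $m(a)\in J'_-(a)$. Hence $m=0$.
\end{proof}

\begin{cor}\label{cor_bound}
If both ends of $\gamma$ are in $Y_0$, the coefficient of $T^u$ in $P(\gamma)$ has weight at most $u$.
\end{cor}

\begin{proof}
Fix $\delta$. For each $b\in Y$, choose a value $e^b$ at $b$ of the section of $\Nn_\delta$. On finite sums $\sum v_uT^u$ with $v_u\in\Vv_b$, we define a new weight
$$w'_b\Big(\sum v_uT^u\Big)=\max_{i,u}\big(w_b(e^b_iv_u)-\nu_i(b)-u\big).$$
Center the notations at $b$, and let $b'$ be close to $b$. Modulo $\{w_{b'}<-\delta\}$, the frame $e^{b'}$ is equal to a value $e$ at $b'$ of the $\delta$-network at $b$. This is also a value at $b$. Modulo the same ideal,
$$\tau_b(b')\equiv\sum e_i^{b'}(e_ie_j^b)\,T^{\mu(y_i(b'))},\qquad\tau_b(b')^{-1}\equiv\sum(e_j^be_i)e_i^{b'}\,T^{-\mu(y_i(b'))},$$
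where we keep only the terms whose parenthesis is non-zero in $A^\delta_b$. For a term of the first sum and $v\in e^b_jV$, lemma \ref{lem_cone} and proposition \ref{prop_size} give
$$w_{b'}(e_i^{b'}e_iv)\leq w_b(v)+\nu_{ij}(b)+h_i(b').$$
For a term of the second sum and $v\in e_i^{b'}V$, they give
$$w_b(e_j^be_iv)\leq w_{b'}(v)+\nu_{ji}(b)-h_i(b').$$
By \eqref{eq_nu}, this says that the two sums do not increase the weights $w'$, as maps from the stalk at $b$ to the stalk at $b'$ and conversely.

By compactness, we can subdivide $\gamma$ so that each piece lies in such a neighbourhood of one of its two ends. Up to a negligible term, $P(\gamma)$ is then equal to a map which does not increase $w'$. At the points of $Y_0$, we have $w'(vT^u)=w(v)-u$. The coefficient of $T^u$ in $P(\gamma)$ thus has weight at most $\max(u,Ll-\delta)$, and we let $\delta$ tend to infinity.
\end{proof}

\subsection{Descent}

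\begin{proof}[Proof of theorem \ref{thmC}]
Let $\Vv$ be the local system with monodromy $\rho$, and let $q:Y\to X$ be given by proposition \ref{prop_exist}. Let $X'\subset X$ be the complement of a proper analytic subset, over which $q$ is an unramified covering. We take the base-point $x_0$ in $X'$, and we apply the previous construction to $q^\ast\Vv$ and $Y_0=q^{-1}(x_0)$.

By the uniqueness in theorem \ref{thm_net}, the transport $P$ is invariant under $H$. We can thus define a representation $\rho_T$ of $\pi_1(X',x_0)$ on $\Vv_{x_0}\otimes\Lambda$, by applying $P$ to any lift of a loop. Consider a small loop around a general point of a divisor in $X\setminus X'$. A lift of this loop is homotopic in $Y$ to a path $\gamma$ which ends at a point fixed by some element of $H$, followed by the reverse of the translate of $\gamma$ by this element. Its transport is therefore trivial. Hence $\rho_T$ factors through $\pi_1(X)$. It is equal to $\rho$ at $T=1$, and corollary \ref{cor_bound} gives the inequality, for the norm at $x_0$.

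By Chevalley's theorem, $G_\rho$ is the stabilizer of a line in a direct sum of tensor powers of $K^r$. This line defines a local subsystem of rank one, which has a harmonic norm. By proposition \ref{prop_P}, applied to its inclusion, the line is preserved by $\rho_T$.
\end{proof}

\section{Integral points}\label{sec_int}

In this section, we deduce theorems \ref{thmA} and \ref{thmB}. We use the following local-global principle.

\begin{thm}[Rumely \cite{Rum}; see also \cite{MB}]\label{thm_rum}
Let $M$ be a number field and let $R\supset\Oo_M$ be a finitely generated domain such that $R\otimes_{\Oo_M}\Qb$ is a domain. Assume that $\mathfrak pR\neq R$ for every maximal ideal $\mathfrak p$ of $\Oo_M$. Then the $\Zb$-points of $\Spec R$ are Zariski dense in $\Spec(R\otimes_{\Oo_M}\Qb)$.
\end{thm}

Let $\Sigma\subset\Hom(\pi_1(X),G)$ be the subset considered in theorem \ref{thmB}. Theorem \ref{thmA} is the case $d=0$. We recall that
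\begin{equation}\label{eq_h1}
\dim H^1(X,W_\rho)=\dim Z^1(\pi_1(X),W_\rho)+\dim H^0(X,W_\rho)-\dim W.
\end{equation}
Let $M$ be a number field over which $G$, $W$ and all irreducible components of $\Sigma$ are defined, and let $Z$ be one of these components, with its reduced structure. Let $R\subset M[Z]$ be the $\Oo_M$-algebra generated by the coefficients of the characteristic polynomials of all elements of $\pi_1(X)$. It is finitely generated. Indeed, these coefficients, for the words in finitely many generic matrices, generate the ring of invariants over $\Z$ \cite{Don}, which is finitely generated \cite{Ses}.

\begin{prop}\label{prop_surj}
For every maximal ideal $\mathfrak p$ of $\Oo_M$, we have $\mathfrak pR\neq R$.
\end{prop}

\begin{proof}
Choose a finite extension $K$ of the completion $M_{\mathfrak p}$, and a point $\rho\in Z(K)$ which lies on no other component of $\Sigma$. A basis $c_1,\dots,c_N$ of $Z^1(\pi_1(X),W_\rho)$ defines a representation
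$$(c_1,\dots,c_N,\rho):\pi_1(X)\to W^N\rtimes G\subset GL(K^r\oplus W\oplus K^N),$$
to which we apply theorem \ref{thmC}. We get a deformation $\rho_T$ of $\rho$, with values in $G_\rho(\Lambda)$ and satisfying the inequality of that theorem, together with $N$ cocycles for $\rho_T$. These cocycles are linearly independent, since they are so at $T=1$. Moreover, $\rho_T$ fixes the vectors of $W$ fixed by $\rho$.

The ring $\Lambda$ is a domain, since its norm is multiplicative. By \eqref{eq_h1}, $\rho_T$ is a point of $\Sigma$ over the field of fractions of $\Lambda$. The closure of this point is irreducible and contains $\rho$, so that it is contained in $Z$. We can thus evaluate the elements of $R$ at $\rho_T$.

The series $\sum c_uT^u\in\Lambda$ such that $|c_u|\leq\exp(u)$ for all $u$ form an $\Oo_K$-algebra $\Lambda^+$. Take an orthogonal basis of $K^r$, with weights $\lambda_k$. In the entry $(k,l)$ of $\rho_T(\gamma)$, the coefficient of $T^u$ has absolute value at most $\exp(u+\lambda_l-\lambda_k)$. The $\lambda_k$ cancel in each term of a principal minor, so that the characteristic polynomial of $\rho_T(\gamma)$ has its coefficients in $\Lambda^+$. Hence $R$ maps to $\Lambda^+$. In the image of an element of $\mathfrak pR$, the coefficient of $T^0$ therefore has absolute value less than $1$. This shows that $1\notin\mathfrak pR$.
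\end{proof}

\begin{proof}[Proof of theorems \ref{thmA} and \ref{thmB}]
The ring $R\otimes_{\Oo_M}\Qb$ is a subring of $\Qb[Z]$, so that theorem \ref{thm_rum} applies. The morphism $Z\to\Spec(R\otimes_{\Oo_M}\Qb)$ is dominant. The image of any non-empty open subset of $Z$ thus contains a non-empty open subset, hence a $\Zb$-point. By the definition of $R$, a $\Qb$-point of $Z$ above it is an integral representation.
\end{proof}

\begin{rem}
One can prescribe a determinant of finite order $N$, by taking for $G$ the group of matrices whose determinant is an $N$-th root of unity. The conjugacy class of a rigid irreducible representation is then open in $\Hom(\pi_1(X),G)$. This is the way in which theorem \ref{thmA} contains the case of isolated points.
\end{rem}

\appendix
\section{Stokes structures}\label{app}

In this appendix, we recall a classical fact about Stokes structures (see \cite{Mal}), in the form used in the proof of proposition \ref{prop_zero}.

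Let $A$ be a ring and let $\eta\in\R^I$. Two frames $e$ and $f$ in $A$ are \emph{$\eta$-equivalent} if $f=ueu^{-1}$ for some $u$ in the unipotent group
$$1+\sum_{\eta_i<\eta_j}e_iAe_j.$$
This group is then the same for $e$ and for $f$, so that we have an equivalence relation. The element $u$ is equal to $\sum f_ie_i$; in particular, it does not depend on $\eta$. The right ideals $\sum_{\eta_i<c}e_iA$ depend only on the equivalence class of $e$.

\begin{defn}
Let $\eta:\Omega\to\R^I$ be a continuous map. A \emph{Stokes structure} on $\Omega$ is the datum of an $\eta(s)$-equivalence class $\Ss_s$ for each $s\in\Omega$, such that the set $\{s\mid e\in\Ss_s\}$ is open for every frame $e$.
\end{defn}

\begin{lem}\label{lem_seg}
Assume that $\Omega=[0,1]$, and that each set $\{\eta_i<\eta_j\}$ is empty or is an interval containing $0$ or $1$. Then some frame $e$ belongs to all the $\Ss_s$. Any other such frame is conjugate to $e$ under $1+\sum e_iAe_j$, where the sum is over the pairs such that $\eta_i<\eta_j$ on the whole of $[0,1]$.
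\end{lem}

\begin{proof}
The second assertion follows from the formula for $u$. For the first one, it is enough by compactness to glue a frame $e$ on $[0,s_0]$ with a frame $f$ on $[s_0,s_1]$. Write $f=ueu^{-1}$, with $u$ in the group attached to $\eta(s_0)$. A pair with $\eta_i(s_0)<\eta_j(s_0)$ satisfies this inequality on $[0,s_0]$ or on $[s_0,1]$. The pairs of each kind define a subgroup. By successive approximation, in the order of increasing $\eta_j(s_0)-\eta_i(s_0)$, we can write $u=u_-u_+$ with $u_-$ in the first subgroup and $u_+$ in the second. The frame $u_-eu_-^{-1}$ is then equivalent to $e$ on $[0,s_0]$ and to $f$ on $[s_0,s_1]$.
\end{proof}

\end{document}
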